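\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage[top=30truemm,bottom=30truemm,left=25truemm,right=25truemm]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemm}[thm]{Lemma}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}
\renewcommand{\labelenumi}{(\roman{enumi})}

\newcommand{\R}{\mathbb{R}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Ex}{\mathbb{E}}
\newcommand{\Pb}{\mathbb{P}}
\newcommand{\FC}{\mathfrak{F}C_b^\infty}
\newcommand{\TV}{d_{\mathrm{TV}}}
\newcommand{\M}{\mathbf{M}}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diag}{diag}
\allowdisplaybreaks

\title[Stochastic quantization of log-concave measures]{Stochastic quantization of log-concave measures and of exponential QFTs in any dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

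\begin{document}

\begin{abstract}
We study the Langevin equation, driven by a cylindrical Brownian motion, of an arbitrary log-concave probability measure in infinite dimensions. We prove that it always has a canonical strong solution. For convex perturbations of a free field in finite volume, the stationary solutions converge in probability, with the noise held fixed, as soon as the Gibbs measures converge weakly. We also prove a dimension-free H\"older estimate for the solution in terms of the total variation distance between Gibbs measures. As an application, we obtain global well-posedness in the whole $L^1$-regime for weighted exponential models with vector charges and vertex insertions on closed manifolds of any dimension. This includes the Liouville and Toda conformal field theories for all subcritical couplings and all insertions allowed by the Seiberg bounds.
\end{abstract}

\maketitle

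\section{Introduction}
We study the equation
\begin{equation}\label{eq:lan}
dX_t=-\frac12\nabla U(X_t)\,dt+dW_t
\end{equation}
on $E\coloneqq\R^{\N}$, where $W=(W^i)_{i\in\N}$ is a sequence of independent Brownian motions. The convex function $U$ is only formal, and we assume only that its Gibbs measure $\mu\propto e^{-U}$ exists. After expansion in an orthonormal basis, \eqref{eq:lan} is the stochastic quantization equation of any Euclidean field with a convex action. Our main example is the weighted exponential model
\begin{equation}\label{eq:spde}
\partial_t\Phi_t=-\frac12A\Phi_t+\frac12J-\frac12\int_{\R^r}\alpha\exp^{\Diamond}(\alpha\cdot\Phi_t)\,\nu(d\alpha)+\dot W_t
\end{equation}
for an $\R^r$-valued field on a closed connected Riemannian manifold $\Sigma$ of dimension $d$. Here $A=(m-\Delta)^{d/2}$ with $m\in\{0,1\}$, $\nu$ is a finite nonnegative measure with compact support, $\exp^\Diamond$ is the Wick exponential and $\dot W$ is a space-time white noise. The source
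\[
J=J_0+\sum_{j}a_j\delta_{z_j},\qquad J_0\in C^\infty(\Sigma;\R^r),\quad a_j\in\R^r,
\]
describes a background charge and vertex operators at finitely many distinct points $z_j$.

The model goes back to \cite{H71,AH74}, and its dynamics has mostly been studied for $\Sigma=\mathbb{T}^2$, $r=1$ and $J=0$. The case $\nu=\delta_\alpha$ was treated in \cite{G20,ORW21,HKK21}, and then in the whole $L^1$-regime $\alpha^2<8\pi$ in \cite{HKK23}. Kusuoka and Nagoji \cite{KN25} allowed charges of both signs when $\alpha^2<4\pi$. Chevyrev and Hofstetter \cite{CH26} recently reached $\alpha^2<8\pi$ for such weights. For the Liouville conformal field theory with vertex operators, the dynamics was introduced in \cite{G20} and constructed globally in \cite{ORTW20}, in the $L^2$-regime and for a restricted set of insertions. All these works estimate the Wick exponential of the linear solution and then solve a PDE for the remainder. At larger charges they rely on the positivity of the heat kernel or on Kato's inequality.

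It is natural to ask whether such an analysis is needed at all, that is, whether the existence of a log-concave Gibbs measure already implies that its equation can be solved as a function of the noise. In finite dimensions this is a theorem of C\'epa \cite{C98}. In infinite dimensions, Dirichlet forms give weak solutions \cite{AR91}. Ambrosio, Savar\'e and Zambotti \cite{ASZ09} constructed a Markov process for every log-concave measure carried by the Hilbert space of the noise, and proved its stability in law. Strong solutions have required further assumptions, even for reflection on a convex set \cite{BDT09,RZZ12}.

In this paper we answer the question affirmatively. Let $\pi_N$ be the projection of $E$ onto the first $N$ coordinates. Given a sequence $\lambda=(\lambda_i)$ of nonnegative numbers, we call a Borel probability measure $\mu$ on $E$ \emph{$\lambda$-log-concave} if
\[
\exp\Big(\frac12\sum_{i\le N}\lambda_ix_i^2\Big)\,\mu\circ\pi_N^{-1}(dx)
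\]
is a log-concave measure on $\R^N$ for each $N$. When $\lambda=0$ we say that $\mu$ is \emph{log-concave}.

Let $x\sim\mu$, let $\zeta$ be a sequence of independent standard Gaussian variables, and take $x,\zeta,W$ independent. For $N\in\N$ and $\tau>0$, write $e^{-U_{N,\tau}}$ for the density of $\pi_N(x+\sqrt\tau\zeta)$, and let $X^{N,\tau}$ solve
\begin{equation}\label{eq:approx}
dX^{N,\tau}_t=-\frac12\nabla U_{N,\tau}(X^{N,\tau}_t)\,dt+\pi_NdW_t,\qquad X^{N,\tau}_0=\pi_N(x+\sqrt\tau\zeta).
\end{equation}

\begin{thm}\label{thm1}
Let $\mu$ be any log-concave probability measure on $E$. As $N\to\infty$ and $\tau\to0$, in any manner, $X^{N,\tau}$ converges in probability in $C([0,\infty);E)$ to a process $X^\mu(x)$ with the following properties.
\begin{enumerate}
\item $X^\mu_t(x)$ is a measurable function of $x$ and $(W_s)_{s\le t}$. The process is Markov, stationary and reversible, with marginal law $\mu$.
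\item If $(y,y')$ is independent of $W$ and both marginal laws are absolutely continuous with respect to $\mu$, then $|X^\mu_t(y)-X^\mu_t(y')|_{\ell^2}\le|y-y'|_{\ell^2}$ for all $t$, almost surely.
\item Suppose that $\mu$ has a logarithmic derivative $b_i\in L^1(\mu)$ in the $i$-th direction. Then
\begin{equation}\label{eq:coord}
X^{\mu,i}_t(x)=x_i+\frac12\int_0^tb_i(X^\mu_s(x))\,ds+W^i_t .
\end{equation}
\end{enumerate}
\end{thm}

The second theorem says that, for a fixed noise, the solution depends continuously on the measure.

\begin{thm}\label{thm2}
\begin{enumerate}
\item Let $\lambda_i\to\infty$, and let $\mu_n$ be $\lambda$-log-concave measures converging weakly to $\mu$. Let $x_n\sim\mu_n$ and $x\sim\mu$ be jointly independent of $W$, with $x_n\to x$ in probability. Then $X^{\mu_n}(x_n)\to X^\mu(x)$ in probability in $C([0,\infty);E)$.
\item For all log-concave $\mu,\mu'$, all $f\in\FC$ and $t\ge0$,
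\begin{equation}\label{eq:holder}
\int_E\Ex\big|f(X^\mu_t(x))-f(X^{\mu'}_t(x))\big|^2\,(\mu\wedge\mu')(dx)\le14\big(\|f\|_\infty^2+t\|\nabla f\|_\infty^2\big)\,\TV(\mu,\mu')^{1/3}.
\end{equation}
\end{enumerate}
\end{thm}

\begin{rem}
Let $A=\diag(\lambda_i)$ with $\lambda_i\to\infty$. Let $V_n$ be smooth convex functions of finitely many coordinates, such that the actions $\frac12\langle x,Ax\rangle+V_n(x)$ have Gibbs measures $\mu_n$. By \eqref{eq:coord}, $X^{\mu_n}$ is the usual stationary solution of
\[
dX_t=-\tfrac12AX_t\,dt-\tfrac12\nabla V_n(X_t)\,dt+dW_t .
\]
So these solutions converge in probability, for suitably coupled initial values, \emph{if and only if} $\mu_n$ converges weakly. The drifts need not converge, and the limit may be singular with respect to the free field. For instance, the theorem covers the penalization of a convex constraint with no assumption on its boundary.

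Theorem \ref{thm1} does not require $\lambda_i\to\infty$, so it also applies to infinite-volume limits of convex models. Theorem \ref{thm2}(i) fails without such a condition. Indeed, let $g,g'$ be independent standard Gaussian variables, and let $\mu_n$ be the law of the sequence with first coordinate $g+g'$, $n$-th coordinate $ng'$ and all others zero. The dynamics freezes $g'$ as $n\to\infty$, while the limit measure has an ergodic Ornstein--Uhlenbeck dynamics.
\end{rem}

We now return to \eqref{eq:spde}. The Green function of $A$ behaves like $\kappa\log(1/\dist)$, where $\kappa\coloneqq2(4\pi)^{-d/2}\Gamma(d/2)^{-1}$. We assume that
\begin{equation}\label{eq:H1}
\kappa|\alpha|^2<2d\quad\text{and}\quad\kappa\,\alpha\cdot a_j<d+\frac{\kappa|\alpha|^2}2\qquad\text{for all }\alpha\in\supp\nu\text{ and all }j .
\end{equation}
When $m=0$, we also assume that
\begin{equation}\label{eq:H2}
\supp\nu\text{ is finite, and }\int_\Sigma J\text{ is an interior point of the convex cone generated by }\supp\nu .
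\end{equation}
Set $S_\epsilon\coloneqq e^{\epsilon^2\Delta}$, $C_\epsilon\coloneqq\kappa\log(1/\epsilon)$ and
\[
V_\epsilon(\phi)\coloneqq\int_{\R^r}\int_\Sigma\exp\Big(\alpha\cdot S_\epsilon\phi(y)-\frac{|\alpha|^2}2C_\epsilon\Big)dy\,\nu(d\alpha).
\]
With $\nabla$ denoting the $L^2$-gradient, the regularized equation is
\begin{equation}\label{eq:reg}
\partial_t\Phi^\epsilon_t=-\frac12A\Phi^\epsilon_t+\frac12J-\frac12\nabla V_\epsilon(\Phi^\epsilon_t)+\dot W_t .
\end{equation}
By Lemma \ref{lem:static} below, its Gibbs measure converges to a probability measure $\mu^{(\nu)}$, and $\nabla V_\epsilon(\phi)$ converges in $\mu^{(\nu)}$-probability to an $\R^r$-valued measure $\mathcal N(\phi)$. This limit defines the integral in \eqref{eq:spde}.

\begin{thm}\label{thm3}
Assume \eqref{eq:H1}, and also \eqref{eq:H2} if $m=0$. Let $\beta,T>0$. Let $\xi$ be independent of $W$, with law absolutely continuous with respect to $\mu^{(\nu)}$, and let $\eta\in L^2(\Sigma;\R^r)$ be non-random.
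\begin{enumerate}
\item The solution of \eqref{eq:reg} with $\Phi^\epsilon_0=\xi+\eta$ converges in probability in $C([0,T];H^{-\beta})$ as $\epsilon\to0$. If $J$ is smooth, the same is true for $\Phi^\epsilon_0=\eta$.
\item For $\Phi_0^\epsilon=\xi$, the limit is $\Phi=X^{\mu^{(\nu)}}(\xi)$. It solves \eqref{eq:spde} in the sense of distributions, and
\begin{equation}\label{eq:class}
\mathrm{Law}(\Phi_t)\ll\mu^{(\nu)}\ \text{ for a.e.\ }t,\qquad\int_0^T\|\mathcal N(\Phi_t)\|_{H^{-d/2}}^2dt<\infty\ \text{ a.s.}
\end{equation}
Two solutions in $C([0,T];H^{-\beta})$ that satisfy \eqref{eq:class} and have the same noise and initial value agree almost surely.
\end{enumerate}
\end{thm}

\begin{rem}
Let $d=2$, $m=0$, $r=1$ and $\nu=c\delta_\gamma$ with $c,\gamma>0$. Put $Q=\frac{4\pi}\gamma+\frac\gamma2$ and $J_0=-\frac Q{2\pi}K$, where $K$ is the Gauss curvature. Then $\mu^{(\nu)}$ is the Liouville conformal field theory of \cite{DKRV16,GRV19}, and our assumptions read
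\[
\gamma^2<8\pi,\qquad a_j<Q,\qquad\sum_ja_j>Q\chi(\Sigma).
\]
These are the subcriticality condition and the Seiberg bounds under which the measure is defined. If $\nu$ is carried by a multiple of a system of simple roots, we obtain the Toda theories of \cite{CRV23}. Adding the lowest root gives the affine Toda models. For a flat torus with $d=4$ and $m=0$, \eqref{eq:spde} is a fourth-order equation, and $\mu^{(\nu)}$ is a higher-dimensional Liouville measure of the kind studied in \cite{Cer22,DHKS24}. To our knowledge, the parabolic equation had not been solved in the whole subcritical range in any of these cases.
\end{rem}

\begin{rem}
For $\Sigma=\mathbb T^2$, $r=1$ and $J=0$, global well-posedness in the $L^1$-regime is due to \cite{CH26}. That paper also obtains almost sure convergence and allows a negative mass, neither of which we prove. Our scheme \eqref{eq:reg} regularizes the action, whereas \cite{KN25,CH26} regularize the noise.
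\end{rem}

Theorem \ref{thm1} rests on two facts. Each Wiener chaos component of $f(X_t)$ is expressed through the semigroup and its gradient, so it converges when the Dirichlet forms do. Convexity bounds the mean chaos order of $f(X_t)$ independently of the dimension, so no variance is lost in the limit.

The chaos formula is due to Veretennikov and Krylov \cite{VK76}, and Le Jan and Raimond \cite{LR02} developed it for Dirichlet forms. Bounds on Malliavin derivatives were used to construct strong solutions in \cite{MP10}. Our convergence of forms is a variant of the one in \cite{KS03}, and the idea that log-concavity forces such convergence comes from \cite{ASZ09}. The conditioning on a noisy observation in Section \ref{sec:cont} is borrowed from stochastic localization and the proximal sampler \cite{E13,CCSW22}.

Section \ref{sec:pre} collects finite-dimensional facts and standard properties of Wick exponentials. Theorems \ref{thm1} and \ref{thm2} are proved in Sections \ref{sec:exist} and \ref{sec:cont}. Section \ref{sec:gwp} proves Theorem \ref{thm3}, using estimates on the Gibbs measure that are established in Section \ref{sec:stoch}. In Section \ref{sec:dir} we compare our solution with the one given by Dirichlet forms.

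\subsection{Notations}
\begin{itemize}
\item $a\lesssim b$ means $a\le Cb$ with $C$ independent of the parameters being varied, and $a\simeq b$ means $a\lesssim b\lesssim a$.
\item We regard $\R^N$ as a subspace of $E$ by adding zero coordinates.
\item $\FC$ consists of the functions on $E$ that are $C_b^\infty$ functions of finitely many coordinates. Gradients are measured in $\ell^2$.
\item $b_i\in L^1(\mu)$ is the logarithmic derivative of $\mu$ in the $i$-th direction if $\int\partial_iu\,d\mu=-\int ub_i\,d\mu$ for all $u\in\FC$.
\item $\|\cdot\|_\mu$ is the norm of $L^2(\mu)$, also for Hilbert space valued functions. The total variation distance is normalized by $\TV(\mu,\mu')=1-(\mu\wedge\mu')(E)$.
\item $\Pi_k$ is the projection onto the $k$-th Wiener chaos of $W$. Random variables independent of $W$ are held fixed when it is applied.
\item $H^s$ is the $L^2$-based Sobolev space of $\R^r$-valued distributions on $\Sigma$.
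\end{itemize}

\section{Preliminaries}\label{sec:pre}

\subsection{Log-concave measures and finite-dimensional dynamics}
Marginals and weak limits of log-concave measures are log-concave \cite{B74,BL76}. We use the Brascamp--Lieb inequality \cite{BL76} in the following form. If $\mu$ is $\lambda$-log-concave on $\R^N$ and $\lambda_1,\dots,\lambda_N>0$, then
\begin{equation}\label{eq:BL}
\mathrm{Var}_\mu(u)\le\sum_{i\le N}\lambda_i^{-1}\|\partial_iu\|_\mu^2
\end{equation}
for Lipschitz $u$. Consequently the covariance of $\mu$ is at most $\diag(\lambda_i^{-1})$, and its centered moments of each order are bounded in terms of $\lambda$.

We call a probability measure $e^{-U}dx$ on $\R^N$ \emph{regular} if $U$ is smooth and convex, and all its derivatives of order at least two are bounded.

\begin{lemm}\label{lem:reg}
If $\mu$ is $\lambda$-log-concave, then $e^{-U_{N,\tau}}dx$ is regular and $\nabla^2U_{N,\tau}\ge\diag\big(\frac{\lambda_i}{1+\tau\lambda_i}\big)$.
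\end{lemm}
\begin{proof}
Let $\mu_y$ be the conditional law of $\pi_Nx$ given $\pi_N(x+\sqrt\tau\zeta)=y$. It is $(\lambda+\tau^{-1})$-log-concave. Differentiation gives $\nabla^2U_{N,\tau}(y)=\tau^{-1}-\tau^{-2}\mathrm{Cov}(\mu_y)$, and the higher derivatives are constant multiples of the higher cumulants of $\mu_y$. Both claims follow from \eqref{eq:BL}.
\end{proof}

For regular $\mu$, let $X_t(x)$ solve \eqref{eq:lan} in $\R^N$ with $X_0=x$. It is smooth in $x$, and its derivatives are bounded by constants on bounded time intervals. The process is reversible for $\mu$, with generator $L=\frac12(\Delta-\nabla U\cdot\nabla)$. Its semigroup $T_t$ preserves $C_b^\infty(\R^N)$, so its Dirichlet form is the closure of $\frac12\|\nabla u\|_\mu^2$ on this space.

\begin{lemm}\label{lem:fin}
Let $\mu$ be regular.
\begin{enumerate}
\item $|X_t(x)-X_t(y)|\le|x-y|$.
\item For $f\in C_b^\infty(\R^N)$ and every $x$, we have $\sum_{k\ge1}k\,\Ex|\Pi_kf(X_t(x))|^2\le t\|\nabla f\|_\infty^2$.
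\item If $X_0\sim\mu$ and $f\in L^2(\mu)$, then
\begin{equation}\label{eq:rep}
f(X_t)=T_tf(X_0)+\int_0^t\nabla T_{t-s}f(X_s)\cdot dW_s,\qquad\int_0^t\|\nabla T_sf\|_\mu^2ds=\|f\|_\mu^2-\|T_tf\|_\mu^2 .
\end{equation}
\item If $X_0\sim\mu$ and $q\ge1$, then $\Ex|X^i_t-X^i_s|^q\le\Ex|W^i_t-W^i_s|^q$.
\end{enumerate}
\end{lemm}
\begin{proof}
Let $Y_{s,t}$ solve $\partial_tY_{s,t}=-\frac12\nabla^2U(X_t)Y_{s,t}$ with $Y_{s,s}=I$. By convexity its operator norm is at most one. Since $\nabla_xX_t=Y_{0,t}$, we get (i). The Malliavin derivative of $F=f(X_t(x))$ is $D_sF=1_{s\le t}Y_{s,t}^{\top}\nabla f(X_t)$. Hence (ii) follows from the identity $\sum_kk\,\Ex|\Pi_kF|^2=\Ex\int|D_sF|^2ds$, see \cite[Section 1.2]{N06}.

For $f\in C_b^\infty$, (iii) follows from It\^o's formula and the It\^o isometry. It extends to $L^2(\mu)$ by density.

Part (iv) is the argument of Lyons and Zheng \cite{LZ88}. The process $X_{T-\cdot}$ solves the same equation with another Brownian motion $\hat W$. Subtracting the two equations gives
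\[
2(X_t-X_s)=(W_t-W_s)-(\hat W_{T-s}-\hat W_{T-t}),
\]
and we apply Minkowski's inequality.
\end{proof}

\subsection{Log-correlated fields and Wick exponentials}
Let $A^{-1}$ be the inverse of $A$ on $(\ker A)^\perp$, extended by zero. Let $G$ be the centered $\R^r$-valued Gaussian field with covariance $A^{-1}$. On $(\ker A)^\perp$ we have $A^{-1}=\Gamma(d/2)^{-1}\int_0^\infty t^{d/2-1}e^{t(\Delta-m)}dt$. The short-time expansion of the heat kernel therefore gives, for the scalar kernels,
\begin{equation}\label{eq:cov}
S_\epsilon S_{\epsilon'}A^{-1}(y,y')=\kappa\log\frac1{\dist(y,y')+\epsilon+\epsilon'}+O(1),\qquad0\le\epsilon,\epsilon'\le1 .
\end{equation}
It also shows that $S_\epsilon^2A^{-1}(y,y)-C_\epsilon$ converges uniformly as $\epsilon\to0$. Define
\[
M_\alpha^\epsilon(dy)\coloneqq\exp\Big(\alpha\cdot S_\epsilon G(y)-\frac{|\alpha|^2}2C_\epsilon\Big)dy .
\]
The following facts on subcritical Gaussian multiplicative chaos are standard. The moment bounds follow from \eqref{eq:cov} by Kahane's comparison inequality in coordinate charts \cite{K85,RV14}. The convergence then follows from Shamov's approximation theorem \cite{S16}.

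\begin{lemm}\label{lem:gmc}
Suppose that $\kappa|\alpha|^2<2d$ on $\supp\nu$, and let $\alpha\in\supp\nu$.
\begin{enumerate}
\item $\int\psi\,dM_\alpha^\epsilon$ converges in $L^1(\Pb)$ for every $\psi\in C(\Sigma)$.
\item There are $p\in(1,2]$ and $\omega>0$ such that $\Ex[M^\epsilon_\alpha(B(y,\varrho))^p]\lesssim\varrho^{d+\omega}$, uniformly in $\alpha$, $y$ and $\epsilon\le\varrho\le1$.
\item $\sup_{\epsilon\le1}\Ex[M_\alpha^\epsilon(B)^{-q}]<\infty$ for every ball $B$ and every $q>0$.
\end{enumerate}
\end{lemm}

\section{Strong solutions for log-concave measures}\label{sec:exist}
This section proves Theorem \ref{thm1}. For a probability measure $\mu$ on $E$ and $f\in L^2(\mu)$, put
\[
I_\mu(f)\coloneqq\inf_{u\in\FC}\big\{\|u-f\|_\mu^2+\|\nabla u\|_\mu^2\big\}.
\]
The map $I_\mu^{1/2}$ is $1$-Lipschitz on $L^2(\mu)$. If $\mu$ is carried by $\R^N$, the infimum may be restricted to $C_b^\infty(\R^N)$.

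Let $\mu_n$ be regular measures on $\R^{N_n}$ with $N_n\to\infty$. Let $x_n\sim\mu_n$ and $x\sim\mu$ be defined on a probability space $\Omega$, independently of $W$. We call $(\mu_n,x_n)$ an \emph{admissible approximation} of $(\mu,x)$ if $x_n\to x$ in probability and
\begin{equation}\label{eq:adm}
\liminf_{n\to\infty}I_{\mu_n}(f)\ge I_\mu(f)\qquad\text{for all }f\in\FC .
\end{equation}
We write $X^n$ for the dynamics of $\mu_n$ started at $x_n$, and $L_n$, $T^n_t$ for its generator and semigroup. For functions with values in a separable Hilbert space, $F_n\rightsquigarrow F$ means that $F_n(x_n)\to F(x)$ in $L^2(\Omega)$.

We first define the candidate limit operators. Let $\mathcal G$ be the closure of $\{(u,\nabla u):u\in\FC\}$ in $L^2(\mu)\oplus L^2(\mu;\ell^2)$. It need not be the graph of an operator. Write $(Rf,Df)$ for the orthogonal projection of $(f,0)$ onto $\mathcal G$. Then $R$ is self-adjoint, $0\le R\le1$ and $\|D\|\le1$.

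The operator $R$ is injective. Indeed, $\|Rf\|_\mu^2+\|Df\|_\mu^2=\langle Rf,f\rangle$, so $Rf=0$ implies $(f,0)\perp\mathcal G$, and hence $f=0$. For $t>0$ let $\psi_t(v)\coloneqq\exp(-t\frac{1-v}{2v})$ and $\chi_t(v)\coloneqq\psi_t(v)/v$. Both extend continuously to $v\in[0,1]$. We set
\[
T_t\coloneqq\psi_t(R),\qquad B_t\coloneqq D\chi_t(R).
\]
These operators depend only on $\mu$. Since $R$ is injective, $T_t$ is a strongly continuous semigroup. For the regular measure $\mu_n$, the same construction gives $R_n=(1-2L_n)^{-1}$, $D_n=\nabla R_n$, the semigroup $T^n_t$, and $B^n_t=\nabla T^n_t$. All operators act componentwise on Hilbert space valued functions.

\begin{lemm}\label{lem:semi}
For an admissible approximation, $F_n\rightsquigarrow F$ implies $T_t^nF_n\rightsquigarrow T_tF$ and $\nabla T^n_tF_n\rightsquigarrow B_tF$ for each $t>0$. Moreover,
\begin{equation}\label{eq:small}
\lim_{\theta\downarrow0}\limsup_{n\to\infty}\int_0^\theta\|\nabla T^n_sF_n\|_{\mu_n}^2ds=0 .
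\end{equation}
\end{lemm}
\begin{proof}
We first show that $R_nF_n\rightsquigarrow RF$ and $D_nF_n\rightsquigarrow DF$. The operators are contractions, so by density and linearity we may assume $F_n=F=f\in\FC$. Given $\theta>0$, choose $u\in\FC$ with $\|u-f\|_\mu^2+\|\nabla u\|_\mu^2\le I_\mu(f)+\theta$. For large $n$, Pythagoras' theorem gives
\[
\|R_nf-u\|_{\mu_n}^2+\|D_nf-\nabla u\|_{\mu_n}^2=\|u-f\|_{\mu_n}^2+\|\nabla u\|_{\mu_n}^2-I_{\mu_n}(f).
\]
By \eqref{eq:adm}, the upper limit of the right-hand side is at most $\theta$. In the same way, $\|Rf-u\|_\mu^2+\|Df-\nabla u\|_\mu^2\le\theta$. Since $(u,\nabla u)(x_n)\to(u,\nabla u)(x)$ in $L^2(\Omega)$ and $\theta$ is arbitrary, the claim follows.

By iteration, $P(R_n)F_n\rightsquigarrow P(R)F$ for polynomials $P$. Uniform approximation extends this to $P\in C([0,1])$, which proves the first assertion. By \eqref{eq:rep}, the upper limit in \eqref{eq:small} equals $\|F\|_\mu^2-\|T_\theta F\|_\mu^2$. This tends to zero with $\theta$.
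\end{proof}

\begin{prop}\label{prop:key}
For an admissible approximation, $X^n$ converges in probability in $C([0,\infty);E)$. The limit at time $t$ is a measurable function of $x$ and $(W_s)_{s\le t}$, and this function depends only on $\mu$.
\end{prop}
\begin{proof}
We claim that for every $k\ge0$, every $t>0$ and every Hilbert space valued sequence $F_n\rightsquigarrow F$,
\begin{equation}\label{eq:chaos}
\Pi_kF_n(X^n_t)\to K_k(t,F)\quad\text{in }L^2,
\end{equation}
where
\[
K_0(t,F)\coloneqq T_tF(x),\qquad K_k(t,F)\coloneqq\int_0^tK_{k-1}(s,B_{t-s}F)\cdot dW_s .
\]
If $F$ takes values in $\mathsf H$, then $B_{t-s}F$ takes values in $\mathsf H\otimes\ell^2$, and the last factor is contracted with $dW$.

For $k=0$, \eqref{eq:chaos} is Lemma \ref{lem:semi}. For $k\ge1$, \eqref{eq:rep} gives
\[
\Pi_kF_n(X^n_t)=\int_0^t\Pi_{k-1}\big[\nabla T^n_{t-s}F_n(X^n_s)\big]\cdot dW_s .
\]
By Lemma \ref{lem:semi} and the induction hypothesis, the integrand converges in $L^2$ to $K_{k-1}(s,B_{t-s}F)$ for each $s\in(0,t)$. By stationarity, its norm is at most $\|\nabla T^n_{t-s}F_n\|_{\mu_n}$. This is bounded uniformly in $n$ and $s\le t-\theta$. The interval $(t-\theta,t)$ contributes arbitrarily little, by \eqref{eq:small} and, for the limit, Fatou's lemma. Thus the integrands converge in $L^2(ds\otimes\Pb)$, and the It\^o isometry yields \eqref{eq:chaos}.

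Now let $f\in\FC$. Lemma \ref{lem:fin}(ii) gives, uniformly in $n$,
\[
\sum_{k>k_0}\Ex|\Pi_kf(X^n_t)|^2\le\frac{t\|\nabla f\|_\infty^2}{k_0}.
\]
Together with \eqref{eq:chaos}, this shows that $f(X^n_t)\to\sum_{k\ge0}K_k(t,f)$ in $L^2$. The sum is a function of $x$ and $(W_s)_{s\le t}$ that is determined by $\mu$.

Take for $f$ the arctangent of the $i$-th coordinate. The laws of $X^{n,i}_t$ are tight, so $X^{n,i}_t$ converges in probability to a finite limit. By Lemma \ref{lem:fin}(iv) and Kolmogorov's criterion, the processes $X^{n,i}$ are tight in $C([0,T])$ for each $T$. Hence the convergence is locally uniform in time, in probability.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm1}]
Take any sequences $N_n\to\infty$ and $\tau_n\to0$. Set $x_n\coloneqq\pi_{N_n}(x+\sqrt{\tau_n}\zeta)$, and let $\mu_n$ be its law, which is regular by Lemma \ref{lem:reg}. For $u\in C_b^\infty(\R^{N_n})$ define $\bar u(x)\coloneqq\Ex[u(x_n)\mid x]$. Then $\bar u\in\FC$ and $\nabla\bar u(x)=\Ex[\nabla u(x_n)\mid x]$. For $f\in\FC$, put $\bar f_n(x)\coloneqq\Ex[f(x_n)\mid x]$. Jensen's inequality gives
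\[
\|u-f\|_{\mu_n}^2+\|\nabla u\|_{\mu_n}^2\ge\|\bar u-\bar f_n\|_\mu^2+\|\nabla\bar u\|_\mu^2\ge I_\mu(\bar f_n).
\]
As $\bar f_n\to f$ uniformly, \eqref{eq:adm} holds. Proposition \ref{prop:key} now gives the convergence to a limit $X=X^\mu(x)$ and its measurability.

Stationarity and reversibility pass to the limit. Convergence in probability persists when the law of $x$ is replaced by an absolutely continuous one. So (ii) follows from Lemma \ref{lem:fin}(i) and Fatou's lemma, on using the same $\zeta$ for $y$ and $y'$.

For the remaining claims we use the following implication, for $p\in\{1,2\}$:
\begin{equation}\label{eq:transfer}
g_n(x_n)\to g(x)\ \text{ in }L^p\quad\Longrightarrow\quad g_n(X^n_s)\to g(X_s)\ \text{ in }L^p .
\end{equation}
To prove it, let $u\in\FC$. By stationarity, the distance between $g_n(X^n_s)$ and $g(X_s)$ is at most
\[
\|g_n-u\|_{L^p(\mu_n)}+\|u(X^n_s)-u(X_s)\|_{L^p}+\|u-g\|_{L^p(\mu)}.
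\]
This converges to $2\|u-g\|_{L^p(\mu)}$, which can be made arbitrarily small.

Taking $g_n=T^n_tf$ in \eqref{eq:transfer}, we obtain $\Ex[f(X_{s+t})\mid x,(W_v)_{v\le s}]=T_tf(X_s)$. So $X$ is Markov with semigroup $T_t$.

Finally, assume that $b_i$ exists and $i\le N_n$. Integration by parts in $x$, with $\zeta$ fixed, gives $\Ex[\partial_iu(x_n)]=-\Ex[u(x_n)b_i(x)]$. Hence
\[
-\partial_iU_{N_n,\tau_n}(x_n)=\Ex[b_i(x)\mid x_n].
\]
We have $\Ex[g(x)\mid x_n]\to g(x)$ in $L^1$ for $g\in\FC$, and therefore for all $g\in L^1(\mu)$. By \eqref{eq:transfer} and dominated convergence in $s$, the $i$-th coordinate of \eqref{eq:approx} converges to \eqref{eq:coord}.
\end{proof}

\section{Continuity with respect to the Gibbs measure}\label{sec:cont}

\begin{proof}[Proof of Theorem \ref{thm2}(i)]
By Theorem \ref{thm1}, we can choose $N_n\ge n$ and $\tau_n\le1/n$ such that the approximation \eqref{eq:approx} of $X^{\mu_n}(x_n)$ lies within $1/n$ of it, in a metric for convergence in probability. We replace $x_n$ by $\pi_{N_n}(x_n+\sqrt{\tau_n}\zeta)$, which still converges to $x$. By Lemma \ref{lem:reg}, we may thus assume that $\mu_n=e^{-U_n}dx$ is regular and
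\[
\nabla^2U_n\ge\diag\Big(\frac{\lambda_i}{1+\tau_n\lambda_i}\Big).
\]
In view of Proposition \ref{prop:key}, it remains to check \eqref{eq:adm}.

Fix $f\in\FC$ and let $u_n\coloneqq R_nf$. This function is Lipschitz, and it satisfies $|u_n|\le\|f\|_\infty$ and
\[
\|u_n-f\|_{\mu_n}^2+\|\nabla u_n\|_{\mu_n}^2=I_{\mu_n}(f)\le\|f\|_\infty^2 .
\]
We shall replace $u_n$ by a function of a fixed number of coordinates without increasing its energy.

Fix $\theta>0$, choose $k$ such that $\lambda_i\ge2\theta$ for $i>k$, and let $n\ge\max(k,2\theta)$. Let $\zeta'$ be an independent standard Gaussian vector in $\R^k$, and set
\[
Y_n\coloneqq\pi_kx_n+\theta^{-1/2}\zeta',\qquad h_n(Y_n)\coloneqq\Ex[u_n(x_n)\mid Y_n],\qquad v_n(y)\coloneqq\Ex\,h_n(\pi_ky+\theta^{-1/2}\zeta').
\]
The conditional law of $x_n$ given $Y_n$ has the potential $U_n(y)+\frac\theta2|\pi_ky-Y_n|^2$, whose Hessian is at least $\theta$. So \eqref{eq:BL} gives
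\[
\theta\,\Ex|h_n(Y_n)-u_n(x_n)|^2\le\|\nabla u_n\|_{\mu_n}^2 .
\]
On the other hand, $\nabla v_n(x_n)=\theta^{1/2}\Ex[h_n(Y_n)\zeta'\mid x_n]$. Bessel's inequality therefore gives
\[
\|\nabla v_n\|_{\mu_n}^2\le\theta\,\Ex|h_n(Y_n)-v_n(x_n)|^2 .
\]
The variable $h_n(Y_n)-v_n(x_n)$ is orthogonal to all functions of $x_n$. Hence the two inequalities combine to
\begin{equation}\label{eq:smooth}
\|\nabla v_n\|_{\mu_n}^2+\theta\|v_n-u_n\|_{\mu_n}^2\le\|\nabla u_n\|_{\mu_n}^2 .
\end{equation}

Since $|h_n|\le\|f\|_\infty$, the sequence $v_n$ is bounded in $C_b^\infty(\R^k)$. The functions $|v_n-f|^2+|\nabla v_n|^2$ are thus uniformly bounded and uniformly Lipschitz in a fixed finite set of coordinates. Their integrals under $\mu_n$ and under $\mu$ differ by $o(1)$. Using \eqref{eq:smooth}, we conclude that
\[
I_\mu(f)^{1/2}\le\liminf_{n\to\infty}\big(\|v_n-f\|_{\mu_n}^2+\|\nabla v_n\|_{\mu_n}^2\big)^{1/2}\le\liminf_{n\to\infty}I_{\mu_n}(f)^{1/2}+\theta^{-1/2}\|f\|_\infty .
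\]
Letting $\theta\to\infty$ proves \eqref{eq:adm}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm2}(ii)]
Apply the Markov kernel $x\mapsto\pi_N(x+\sqrt\tau\zeta)$ to $\mu$ and $\mu'$. It does not increase their total variation distance, and it maps $\mu\wedge\mu'$ to a measure below both images. By Theorem \ref{thm1}, it therefore suffices to prove \eqref{eq:holder} for the dynamics $X,X'$ of two regular measures on $\R^N$. Let $L,L'$ be their generators, and write
\[
\sigma\coloneqq\mu\wedge\mu',\qquad\delta\coloneqq\TV(\mu,\mu'),\qquad a\coloneqq\|f\|_\infty,\qquad\ell\coloneqq\|\nabla f\|_\infty .
\]
We may assume $0<\delta<1$.

Let $\mathsf H$ be the Hilbert space of square integrable functions of $W$. For $\rho\in(0,1)$, define the $\mathsf H$-valued function
\[
F_t(x)\coloneqq\sum_{k\ge0}\rho^k\Pi_kf(X_t(x)),
\]
and define $F'_t$ in the same way from $X'$. These functions are smooth in $x$, with bounded derivatives. They satisfy $|F_t|\le a$ and, by Lemma \ref{lem:fin}(i), $|\nabla F_t|\le\ell$. Since $(1-\rho^k)^2\le k(1-\rho)$, Lemma \ref{lem:fin}(ii) gives
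\begin{equation}\label{eq:damp}
|F_t(x)-f(X_t(x))|_{\mathsf H}^2\le(1-\rho)t\ell^2 .
\end{equation}

By Mehler's formula, $\langle F_t(x),F'_t(y)\rangle$ is the expectation of $f(X_t(x))f(X'_t(y))$ when the two equations are driven by Brownian motions with correlation $\rho^2$. The backward Kolmogorov equation of this pair is
\begin{equation}\label{eq:kol}
\partial_t\langle F_t(x),F'_t(y)\rangle=\langle LF_t(x),F'_t(y)\rangle+\langle F_t(x),L'F'_t(y)\rangle+\rho^2\langle\nabla F_t(x),\nabla F'_t(y)\rangle .
\end{equation}
The corresponding identities hold for the pairs $(F,F)$ and $(F',F')$.

Apply $\nabla_x\cdot\nabla_y$ to the identity for $(F,F)$, set $y=x$, and integrate against $\mu$. This gives
\[
\frac d{dt}\|\nabla F_t\|_\mu^2=-4\|LF_t\|_\mu^2+\rho^2\|\nabla^2F_t\|_\mu^2 .
\]
Bochner's formula and the convexity of $U$ give
\[
4\|LF_t\|_\mu^2=\|\nabla^2F_t\|_\mu^2+\int\langle\nabla F_t,\nabla^2U\,\nabla F_t\rangle\,d\mu\ge\|\nabla^2F_t\|_\mu^2 .
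\]
Consequently,
\begin{equation}\label{eq:boch}
\int_0^t\|LF_s\|_\mu^2ds\le\frac{\ell^2}{4(1-\rho^2)},
\end{equation}
and the same bound holds for $L'F'$ and $\mu'$.

Put $Z\coloneqq F-F'$. By \eqref{eq:kol},
\[
\frac d{dt}\|Z_t\|_\sigma^2=2\int\langle LF_t-L'F'_t,Z_t\rangle\,d\sigma+\rho^2\|\nabla Z_t\|_\sigma^2 .
\]
The measure $\mu-\sigma$ is nonnegative, is bounded by $\mu$ and has mass $\delta$. Also $|Z_t|\le2a$ and $-\langle\nabla F_t,\nabla Z_t\rangle\le\ell^2/4$. We replace $\sigma$ by $\mu$, integrate by parts, and return to $\sigma$:
\begin{align*}
2\int\langle LF_t,Z_t\rangle\,d\sigma&\le-\int\langle\nabla F_t,\nabla Z_t\rangle\,d\mu+4a\sqrt\delta\,\|LF_t\|_\mu\\
&\le-\int\langle\nabla F_t,\nabla Z_t\rangle\,d\sigma+\frac{\ell^2\delta}4+4a\sqrt\delta\,\|LF_t\|_\mu .
\end{align*}
Adding the analogous inequality for $F'$, $-Z$ and $\mu'$, we find
\[
\frac d{dt}\|Z_t\|_\sigma^2\le-(1-\rho^2)\|\nabla Z_t\|_\sigma^2+\frac{\ell^2\delta}2+4a\sqrt\delta\big(\|LF_t\|_\mu+\|L'F'_t\|_{\mu'}\big).
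\]
As $Z_0=0$, \eqref{eq:boch} yields
\[
\|Z_t\|_\sigma^2\le\frac{t\ell^2\delta}2+4a\ell\sqrt{\frac{t\delta}{1-\rho}} .
\]
Choose $1-\rho=\delta^{1/3}$ and use \eqref{eq:damp} for both $F$ and $F'$. The left-hand side of \eqref{eq:holder} is then at most
\[
3\Big(2t\ell^2+\frac{t\ell^2}2+4a\ell\sqrt t\Big)\delta^{1/3}\le14(a^2+t\ell^2)\delta^{1/3}.\qedhere
\]
\end{proof}

\section{Global well-posedness in the $L^1$-regime}\label{sec:gwp}
We now prove Theorem \ref{thm3}. Let $(e_i)$ be an orthonormal basis of $L^2(\Sigma;\R^r)$ consisting of eigenfunctions of $\Delta$, with $Ae_i=\lambda_ie_i$ and $\lambda_i$ nondecreasing. We identify a distribution $\phi$ with the sequence $\phi_i=\langle\phi,e_i\rangle$, $i\ge1$. Then $\|\phi\|_{H^s}^2\simeq\sum_i(1+\lambda_i)^{2s/d}\phi_i^2$, and Weyl's law gives $1+\lambda_i\simeq i$. By \eqref{eq:cov}, $g\coloneqq A^{-1}J$ belongs to $L^2$.

Let $\mu_0$ be the product of the measures $\exp(-\frac12\lambda_i\phi_i^2+\langle J,e_i\rangle\phi_i)\,d\phi_i$, where the factors with $\lambda_i>0$ are normalized. The Gibbs measure of \eqref{eq:reg} is the probability measure $\mu_\epsilon\propto e^{-V_\epsilon}\mu_0$. From now on we write $\mu$ for $\mu^{(\nu)}$. The next lemma concerns only these measures, and it is proved in Section \ref{sec:stoch}.

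\begin{lemm}\label{lem:static}
\begin{enumerate}
\item $\delta_\epsilon\coloneqq\TV(\mu_\epsilon,\mu)\to0$ for a probability measure $\mu$ equivalent to $\mu_0$. Both $\mu_\epsilon$ and $\mu$ are $\lambda$-log-concave.
\item $\nabla V_\epsilon(\phi)$ converges weakly, in $\mu$-probability, to a finite $\R^r$-valued measure $\mathcal N(\phi)$. The logarithmic derivatives of $\mu_\epsilon$ and $\mu$ are square integrable, and they equal $\langle-A\phi+J-\nabla V_\epsilon(\phi),e_i\rangle$ and $\langle-A\phi+J-\mathcal N(\phi),e_i\rangle$ respectively.
\item For each $q\ge1$, $\int|\phi_i-g_i|^qd\mu_\epsilon\lesssim\lambda_i^{-q/2}$, uniformly in small $\epsilon$ and in $i$ with $\lambda_i>0$. The same holds for $\mu$.
\item $\int\|\mathcal N(\phi)\|_{H^{-d/2}}^2\mu(d\phi)<\infty$.
\end{enumerate}
\end{lemm}

Part (iv) will be used only for \eqref{eq:class} and the uniqueness statement.

For $\phi\in H^{-\beta}$, let $Z(\phi)\in C([0,T];H^{-\beta})$ solve the linear equation $\partial_tZ=-\frac12AZ+\frac12J+\dot W$ with $Z_0=\phi$. In terms of $u=\Phi^\epsilon-Z$, equation \eqref{eq:reg} becomes
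\[
\partial_tu=-\tfrac12Au-\tfrac12\nabla V_\epsilon(Z+u),\qquad u_0=0 .
\]
The map $\nabla V_\epsilon:H^{-\beta}\to L^2$ is Lipschitz on bounded sets. Since $V_\epsilon$ is convex and nonnegative, $-\langle\nabla V_\epsilon(Z+u),u\rangle\le V_\epsilon(Z)$. Thus \eqref{eq:reg} has a unique global solution $\Phi^\epsilon(\phi)$, and
\begin{equation}\label{eq:energy}
\|\Phi^\epsilon_t(\phi)-Z_t(\phi)\|_{L^2}^2\le\int_0^tV_\epsilon(Z_s(\phi))\,ds .
\end{equation}
The monotonicity of $\nabla V_\epsilon$ also gives
\begin{equation}\label{eq:contr}
\|\Phi^\epsilon_t(\phi+h)-\Phi^\epsilon_t(\phi)\|_{L^2}\le\|h\|_{L^2}.
\end{equation}

\begin{lemm}\label{lem:conv}
$\Phi^\epsilon(\phi)$ converges to $X^\mu(\phi)$ in $C([0,T];H^{-\beta})$, in $\mu\otimes\Pb$-probability.
\end{lemm}
\begin{proof}
Let $X$ be the stationary process $X^{\mu_\epsilon}$ or $X^\mu$, and let $q>\max(2,d/\beta)$. By Fatou's lemma, $X$ satisfies Lemma \ref{lem:fin}(iv). For $\lambda_i>0$, divide $[0,T]$ into $O(\lambda_i)$ intervals of length at most $\lambda_i^{-1}$. We apply Lemma \ref{lem:static}(iii) at their left endpoints and Kolmogorov's criterion on each interval. This gives
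\[
\Ex\sup_{t\le T}|X^i_t-g_i|^q\lesssim\lambda_i^{1-q/2}.
\]
Hence, for large $N$ and uniformly in small $\epsilon$,
\begin{equation}\label{eq:tail}
\Ex\sup_{t\le T}\|(1-\pi_N)(X_t-g)\|_{H^{-\beta}}^2\lesssim\sum_{i>N}i^{-1+\frac2q-\frac{2\beta}d},
\end{equation}
and the right-hand side tends to zero as $N\to\infty$.

In particular, $X^{\mu_\epsilon}$ has paths in $C([0,T];H^{-\beta})$. By Theorem \ref{thm1}(iii) and Lemma \ref{lem:static}(ii), it solves \eqref{eq:reg}. Therefore $X^{\mu_\epsilon}(\phi)=\Phi^\epsilon(\phi)$ almost surely, for almost every $\phi$.

Along any sequence $\epsilon\to0$, couple $x_\epsilon\sim\mu_\epsilon$ with $x\sim\mu$ so that $\Pb(x_\epsilon\ne x)=\delta_\epsilon$. By Theorem \ref{thm2}(i) and \eqref{eq:tail}, $\Phi^\epsilon(x_\epsilon)\to X^\mu(x)$ in probability in $C([0,T];H^{-\beta})$. Since $\delta_\epsilon\to0$, the same holds for $\Phi^\epsilon(x)$.
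\end{proof}

\begin{proof}[Proof of Theorem \ref{thm3}(i)]
By \eqref{eq:contr}, it suffices to consider $\eta$ in the linear span of the $e_i$. Translation by such an $\eta$ preserves the null sets of $\mu$. So Lemma \ref{lem:conv} applies to the initial value $\xi+\eta$.

Now let $J$ be smooth and consider the initial value $\eta$. We compare it with an auxiliary random initial value. Let $\xi$ be the sum of $G$ and an independent standard Gaussian element of $\ker A$, both independent of $W$. As $g$ is smooth, the law of $\xi$ is equivalent to $\mu$.

For $t\le1$, the fields $S_\epsilon Z_t(\eta)$ and $S_\epsilon Z_t(\xi)$ are Gaussian, with bounded means and with pointwise covariances at most $(C_\epsilon+O(1))I$. Hence $\Ex V_\epsilon(Z_t)\lesssim1$ in both cases. By \eqref{eq:energy}, for $s\le1$ and both initial values,
\begin{equation}\label{eq:short}
\Ex\sup_{t\le s}\|\Phi^\epsilon_t-Z_t\|_{L^2}^2\lesssim s .
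\end{equation}
With $h\coloneqq e^{-sA/2}(\eta-\xi)\in L^2$, it follows that
\begin{equation}\label{eq:restart}
\Ex\|\Phi^\epsilon_s(\eta)-\Phi^\epsilon_s(\xi)-h\|_{L^2}^2\lesssim s .
\end{equation}

We claim that, for fixed $s$, the solution of \eqref{eq:reg} restarted at time $s$ from $\Phi^\epsilon_s(\xi)+h$ converges in probability. Granting this, \eqref{eq:contr}, \eqref{eq:short} and \eqref{eq:restart} show that $\Phi^\epsilon(\eta)$ is Cauchy in probability, because $s$ is arbitrary.

By \eqref{eq:contr}, we may replace $h$ in the claim by a random variable with finitely many values in the span of the $e_i$. It then suffices to treat each value $h_0$ separately. Put $\xi_\epsilon\coloneqq\Phi^\epsilon_s(\xi)+h_0$. These variables are independent of the noise after time $s$. They converge in probability to $\xi'\coloneqq X^\mu_s(\xi)+h_0$, whose law is absolutely continuous with respect to $\mu$.

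For each $\theta>0$, the law of $\xi$ is bounded by $C_\theta\mu$ plus a measure of mass $\theta$. Since $\mu_\epsilon$ is invariant for \eqref{eq:reg},
\[
\Pb(\xi_\epsilon\in B)\le\theta+C_\theta\big(\mu(B-h_0)+2\delta_\epsilon\big)
\]
for Borel sets $B$. Therefore
\begin{equation}\label{eq:contig}
\lim_{v\downarrow0}\limsup_{\epsilon\to0}\sup\{\Pb(\xi_\epsilon\in B):\mu(B)\le v\}=0 .
\end{equation}

View $\Phi^\epsilon$ and $X^\mu$ as maps from $H^{-\beta}$ to the space of $C([0,T];H^{-\beta})$-valued functions of the noise after time $s$. With convergence in probability, this is a separable metric space. By Lemma \ref{lem:conv} and \eqref{eq:contig}, the distance between $\Phi^\epsilon(\xi_\epsilon)$ and $X^\mu(\xi_\epsilon)$ tends to zero in probability. By Lusin's theorem, $X^\mu$ is continuous on compact sets of $\mu$-measure arbitrarily close to one. Using \eqref{eq:contig} again, we get $X^\mu(\xi_\epsilon)\to X^\mu(\xi')$ in probability. This proves the claim.
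\end{proof}

\begin{proof}[Proof of Theorem \ref{thm3}(ii)]
Lemma \ref{lem:conv} identifies the limit. If $\xi\sim\mu$, the equation follows from Theorem \ref{thm1}(iii) and Lemma \ref{lem:static}(ii), while \eqref{eq:class} follows from stationarity and Lemma \ref{lem:static}(iv). Both properties persist for absolutely continuous initial laws.

For uniqueness, we first show that $\mathcal N$ is monotone on a set of full measure. By Lemma \ref{lem:static}(i), the density of $\mu\circ\pi_N^{-1}$ has the form
\[
\exp\Big(\sum_{i\le N}\big(-\tfrac12\lambda_i\phi_i^2+\langle J,e_i\rang\phi_i\big)-V^{(N)}(\pi_N\phi)\Big),
\]
where $V^{(N)}$ is finite and convex. By Lemma \ref{lem:static}(ii),
\[
\nabla V^{(N)}(\pi_N\phi)=\Ex_\mu[\pi_N\mathcal N\mid\pi_N\phi]\qquad\mu\text{-a.e.}
\]
By Lemma \ref{lem:static}(iv) and martingale convergence, this tends to $\mathcal N$ in $L^2(\mu;H^{-d/2})$. Along a subsequence, it converges in $H^{-d/2}$ at every point of a set $E_1$ with $\mu(E_1)=1$. Passing to the limit in the monotonicity of $\nabla V^{(N)}$, we obtain
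\begin{equation}\label{eq:mono}
\langle\mathcal N(\phi)-\mathcal N(\phi'),\phi-\phi'\rangle\ge0\qquad\text{whenever }\phi,\phi'\in E_1\text{ and }\phi-\phi'\in H^{d/2}.
\end{equation}

Let $\Phi,\Phi'$ be two solutions as in the statement. Their difference $w$ satisfies
\[
\partial_tw=-\tfrac12Aw-\tfrac12\big(\mathcal N(\Phi)-\mathcal N(\Phi')\big),\qquad w_0=0,
\]
and the forcing belongs to $L^2([0,T];H^{-d/2})$. By linear parabolic theory, $w\in C([0,T];L^2)\cap L^2([0,T];H^{d/2})$ and
\[
\|w_t\|_{L^2}^2=-\int_0^t\langle Aw_s,w_s\rangle\,ds-\int_0^t\langle\mathcal N(\Phi_s)-\mathcal N(\Phi'_s),w_s\rangle\,ds .
\]
By \eqref{eq:class}, almost surely $\Phi_s,\Phi'_s\in E_1$ for almost every $s$. So \eqref{eq:mono} gives $w=0$.
\end{proof}

\begin{rem}
For $\xi\sim\mu$ and $f\in\FC$, Theorem \ref{thm2}(ii) gives
\[
\sup_{t\le T}\Ex|f(\Phi^\epsilon_t)-f(\Phi_t)|^2\lesssim\delta_\epsilon^{1/3}.
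\]
Thus any rate of convergence for the Gibbs measures yields a strong rate for the dynamics.
\end{rem}

\section{Stochastic estimates}\label{sec:stoch}
This section proves Lemma \ref{lem:static}. Under $\mu_0$ we have $\phi=c+g+G$. If $m=1$, then $c=0$. If $m=0$, the constant $c\in\R^r$ has a distribution proportional to $e^{\mathbf s\cdot c}dc$, where $\mathbf s\coloneqq\int_\Sigma J$. Define a random measure on $\supp\nu\times\Sigma$ by
\[
\M_\epsilon(d\alpha,dy)\coloneqq e^{\alpha\cdot S_\epsilon g(y)}M^\epsilon_\alpha(dy)\,\nu(d\alpha).
\]
Then
\[
V_\epsilon(\phi)=\int e^{\alpha\cdot c}\,d\M_\epsilon,\qquad\nabla V_\epsilon(\phi)=S_\epsilon\int\alpha e^{\alpha\cdot c}\,\M_\epsilon(d\alpha,\cdot).
\]
For $D\subset\Sigma$ we abbreviate $\M_\epsilon(\supp\nu\times D)$ to $\M_\epsilon(D)$. The letter $\omega$ denotes a positive exponent that may change from line to line.

\begin{lemm}\label{lem:ins}
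$\Ex[1\wedge\M_\epsilon(B(z_j,\varrho))]\lesssim\varrho^\omega$ for $\epsilon\le\varrho\le1$.
\end{lemm}
\begin{proof}
We may assume that $\varrho$ is small. Split the ball into dyadic annuli and an inner ball with radius in $[\epsilon,2\epsilon]$. Let $D$ be one of these pieces, with outer radius $e^{-l}$. It suffices to show that $\Ex[1\wedge\M_\epsilon(D)]\lesssim e^{-\omega l}$.

By \eqref{eq:cov}, $e^{\alpha\cdot S_\epsilon g}\lesssim e^{\kappa l\alpha\cdot a_j}$ on $D$. The Gaussian vector $Y\coloneqq S_{e^{-l}}G(z_j)$ has covariance $(\kappa l+O(1))I$. For $y\in D$, its covariance with $S_\epsilon G(y)$ has the same form. For $\theta>0$, we have $1_{\{|Y|\le\theta l\}}\le e^{|\alpha|\theta l-\alpha\cdot Y}$. A Gaussian computation then gives
\[
\Ex[\M_\epsilon(D);|Y|\le\theta l]\lesssim\sup_{\alpha\in\supp\nu}\exp\Big(l\Big(\kappa\,\alpha\cdot a_j-d-\frac{\kappa|\alpha|^2}2+|\alpha|\theta\Big)\Big).
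\]
By \eqref{eq:H1} and the compactness of $\supp\nu$, this is $O(e^{-\omega l})$ for small $\theta$. Finally, $\Pb(|Y|>\theta l)\lesssim e^{-\omega l}$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:static}(i)--(iii)]
Away from the points $z_j$, $S_\epsilon g\to g$ locally uniformly. By Lemma \ref{lem:gmc}(i), dominated convergence in $\alpha$, and Lemma \ref{lem:ins}, the measure $\M_\epsilon$ converges weakly in probability to a finite measure $\M$. We set
\[
V\coloneqq\int e^{\alpha\cdot c}\,d\M,\qquad\mathcal N\coloneqq\int\alpha e^{\alpha\cdot c}\,\M(d\alpha,\cdot).
\]

Suppose that $m=0$, and put $Y_\epsilon\coloneqq1\wedge\min_{\alpha\in\supp\nu}\M_\epsilon(\{\alpha\}\times\Sigma)$. Lemma \ref{lem:gmc}(iii), applied to a ball away from the $z_j$, shows that all negative moments of $Y_\epsilon$ are bounded in $\epsilon$. Let $v(c)\coloneqq\max_{\alpha\in\supp\nu}\alpha\cdot c$, so that $V_\epsilon\ge Y_\epsilon e^{v(c)}$.

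By \eqref{eq:H2}, there is $\theta>0$ such that $\mathbf s+\theta c/|c|$ is a nonnegative combination of points of $\supp\nu$, with coefficients bounded uniformly in $c\neq0$. Thus $\mathbf s\cdot c\le Cv(c)_+-\theta|c|$. Maximizing over $v(c)$, we get
\begin{equation}\label{eq:dom}
(1+V_\epsilon^2)\,e^{\mathbf s\cdot c-V_\epsilon}\lesssim e^{\mathbf s\cdot c-V_\epsilon/2}\lesssim e^{-\theta|c|}\,Y_\epsilon^{-C}.
\end{equation}
The same bound holds for $V$, with $Y_0\coloneqq\lim Y_\epsilon$. If $m=1$, then \eqref{eq:dom} holds trivially with $c=0$ and $Y_\epsilon=1$.

Vitali's theorem now gives $e^{-V_\epsilon}\to e^{-V}$ in $L^1(\mu_0)$. So $\mu_\epsilon$ converges in total variation to $\mu\propto e^{-V}\mu_0$, which is equivalent to $\mu_0$.

For $N\ge\dim\ker A$, consider the integral of $e^{-V_\epsilon}$ over the Gaussian coordinates $\phi_i$ with $i>N$. It is the limit as $k\to\infty$ of the same integral with $V_\epsilon\circ\pi_k$ in place of $V_\epsilon$. By Pr\'ekopa's theorem, it is therefore a log-concave function of $\pi_N\phi$. Hence $\mu_\epsilon$ is $\lambda$-log-concave, and so is its limit $\mu$. This proves (i).

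One-dimensional integration by parts gives the logarithmic derivatives of $\mu_\epsilon$. For fixed $i$ we have $|\langle\nabla V_\epsilon,e_i\rangle|\lesssim V_\epsilon$. So \eqref{eq:dom} gives square integrability, and it allows us to pass to the limit in the integration by parts formula. This proves (ii).

Finally, $\phi_i-g_i=\langle G,e_i\rangle$ when $\lambda_i>0$. Thus (iii) follows from \eqref{eq:dom} and the Cauchy--Schwarz inequality.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:static}(iv)]
For $k\ge0$, let
\[
Q_k(c)\coloneqq\iint1_{\{\dist(y,y')\le2^{-k}\}}\,e^{(\alpha+\alpha')\cdot c}\,\M(d\alpha,dy)\,\M(d\alpha',dy').
\]
Then $Q_k(c)\le V^2$. The kernel of $(1-\Delta)^{-d/2}$ is $O(1+\log_+(1/\dist))$, so
\begin{equation}\label{eq:Nsum}
\|\mathcal N\|_{H^{-d/2}}^2\lesssim V^2+\sum_{k\ge0}Q_k(c).
\end{equation}

Fix a small $\vartheta\in(0,1)$. Cover the set $\{y:\min_j\dist(y,z_j)\ge4\cdot2^{-\vartheta k}\}$ by $O(2^{kd})$ balls of radius $2^{-k}$ centered in it. Let $\mathcal B_k$ be the family of their doubles. Then
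\[
Q_k(0)\le\sum_j\M(B(z_j,5\cdot2^{-\vartheta k}))^2+\sum_{B\in\mathcal B_k}\M(B)^2 .
\]
On each $B\in\mathcal B_k$ we have $e^{\alpha\cdot S_\epsilon g}\lesssim2^{C\vartheta k}$. By Lemma \ref{lem:gmc}(ii), Jensen's inequality in $\alpha$ and Fatou's lemma,
\[
\sum_{B\in\mathcal B_k}\Ex[\M(B)^p]\lesssim2^{(Cp\vartheta-\omega)k},
\]
where $C$ and $\omega$ do not depend on $\vartheta$. We choose $\vartheta$ so that this exponent is negative. Since $1\wedge v^2\le v^p$ for $v\ge0$, Lemma \ref{lem:ins} then gives
\begin{equation}\label{eq:Qk}
\Ex[1\wedge Q_k(0)]\lesssim2^{-\omega k}.
\end{equation}

The Gibbs weight removes the truncation in \eqref{eq:Qk}. Let $\alpha_0$ be an upper bound for $|\alpha|$ on $\supp\nu$. With $\theta$ as in \eqref{eq:dom}, choose $q\in(0,\frac12]$ such that $2\alpha_0q<\theta$. Then
\[
Q_k(c)\le(1+V^2)\big(1\wedge Q_k(c)\big)\le(1+V^2)\,e^{2\alpha_0q|c|}\big(1\wedge Q_k(0)\big)^q .
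\]
By \eqref{eq:dom}, H\"older's inequality and \eqref{eq:Qk},
\[
\int Q_k\,d\mu\lesssim\Ex\big[Y_0^{-C}(1\wedge Q_k(0))^q\big]\lesssim2^{-q\omega k}.
\]
Also $\int V^2d\mu<\infty$ by \eqref{eq:dom}. Summing over $k$ in \eqref{eq:Nsum} completes the proof.
\end{proof}

\section{A remark on Dirichlet forms}\label{sec:dir}
Let $\mu$ be a log-concave measure on $E$ with logarithmic derivatives $b_i\in L^2(\mu)$ for all $i$. The measure $\mu^{(\nu)}$ is an example. Integration by parts shows that the form
\[
\mathcal E(u,v)\coloneqq\frac12\int\langle\nabla u,\nabla v\rangle_{\ell^2}\,d\mu,\qquad u,v\in\FC,
\]
is closable. The space $\mathcal G$ of Section \ref{sec:exist} is then the graph of the closed gradient, and $T_t$ is the semigroup of the closed form. For the scalar exponential models on $\mathbb T^2$, the associated diffusion was identified with the solution of the stochastic PDE in \cite{HKK21,HKK23,KN25}. The same identification holds in general.

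\begin{prop}
Let $\Psi$ be a continuous $E$-valued Markov process with initial law $\mu$, associated with the closure of $\mathcal E$. Then the processes
\[
\mathcal W^i_t\coloneqq\Psi^i_t-\Psi^i_0-\frac12\int_0^tb_i(\Psi_s)\,ds,\qquad i\in\N,
\]
are independent Brownian motions, independent of $\Psi_0$. Almost surely, $\Psi$ equals the solution $X^\mu(\Psi_0)$ driven by $\mathcal W$.
\end{prop}
\begin{proof}
The processes $\Psi$ and $X^\mu(x)$ have the same initial law and the same semigroup, and hence the same law. By \eqref{eq:coord}, $W$ is obtained from $X^\mu(x)$ by the formula that defines $\mathcal W$ from $\Psi$. So $(\Psi,\mathcal W)$ has the law of $(X^\mu(x),W)$, and the claim follows from Theorem \ref{thm1}(i).
\end{proof}

Thus, for log-concave measures, the stationary weak solutions constructed by the method of \cite{AR91} are always strong solutions.

\end{document}
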